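# The Critical Disorder of the Superfluid–Bose-Glass Transition at Large Spin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how much disorder destroys superfluidity in the spin-$S$ XY magnet with a random transverse field when quantum fluctuations are weak. In 1D a finite disorder, independent of $S$, suffices, as the gaussian theory predicted. In every dimension $d\ge2$ we prove instead that the critical disorder diverges as $(\ln S)^{d/2}/(\ln\ln S)^{(d-1)/2}$. We give the exact prefactor in terms of a continuum percolation threshold. No spin-wave approximation is made.

---

A random potential can turn a superfluid of repulsive bosons into an insulating Bose glass [1,2]. The classical ground state stays ordered however strong the disorder is [1]. The transition is therefore caused by quantum fluctuations, and it is natural to ask where it lies when they are weak. Nisamaneephong, Zhang and Ma [3] posed this question for a spin-$S$ model in which $1/S$ measures the fluctuations. From numerical solutions of the gaussian theory they concluded that, in both 1D and 2D, the critical disorder remains finite as $S\to\infty$.

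Here we answer the question for the exact ground state. The Hamiltonian, on a periodic cube of side $R$ in $\mathbb Z^d$, is
$$H=-\frac1{2S}\sum_{\langle x,y\rangle}(S_x^+S_y^-+S_x^-S_y^+)-\sum_x h_xS_x^z,\qquad h_x=h\xi_x. \tag{1}$$
Up to a relabeling of axes, this is $S$ times the spin-$S$ Hamiltonian of Ref. [3] with $J=1$. The $\xi_x$ are independent. Their density $P$ has bounded variation and finite moments of all orders, and is continuous and positive at $0$. Gaussian and box distributions both qualify. The ground state, taken over all values of the total $S^z$, is almost surely unique and nonnegative in the $S^z$ basis. We study
$$g(x)=S^{-2}\,\mathbb E\langle S_0^+S_x^-\rangle\ge0,$$
where $\mathbb E$ is the disorder average.

For $d\ge2$, let $\lambda_d$ be the critical intensity for percolation of a Poisson process in $\mathbb R^d$, with points joined when their $\ell^1$ distance is at most 1. Define
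$$h_*(S)^2=\frac{2^{2d+2}\,d^{2-d}\,P(0)^2}{\lambda_d}\;\frac{(\ln S)^d}{(\ln\ln S)^{d-1}}. \tag{2}$$
We prove three statements. In the last two, $d\ge2$, $\delta\in(0,1)$ is arbitrary, and $S\ge S_0(d,P,\delta)$.

1) In 1D there is an $h_0$, independent of $S$, such that $g(x)\le C_S|x|^{-7}$ for all $h\ge h_0$, uniformly in $R$.

2) If $h\ge(1+\delta)h_*(S)$, then $g(x)\le C_S|x|^{-7d}$, uniformly in $R$.

3) If $0<h\le(1-\delta)h_*(S)$, then $\liminf_{R\to\infty}R^{-d}\sum_xg(x)\ge S^{-\delta}$.

Thus the conclusion of Ref. [3] holds in 1D and fails in 2D. For gaussian disorder in 2D, the numerical value $\lambda_2\approx2.198$ [4] gives $h_*\approx2.15\ln S/\sqrt{\ln\ln S}$.

At $h=0$, order in $d\ge2$ was proved by reflection positivity [5], which a random field destroys. Localization of the $S=1/2$ chain follows from free fermions [6], a method unavailable at larger $S$. The 2D spin-wave calculation has been repeated on larger lattices for binary disorder [7]. A picture of condensate lakes joined by tunneling appears in heuristic work on the dilute Bose gas [8]. We know of no previous determination of the large-$S$ phase boundary of (1).

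The following heuristic explains (2), and is not used in the proofs. At large $h$ nearly all spins are frozen along their fields. Two neighbors tilt and form a lake if $|h_xh_y|<1$, and such pairs have density $\rho\simeq8dP(0)^2\ln h/h^2$. A lake has charging energy of order $1/S$. Two lakes a distance $r$ apart have Josephson coupling of order $Sh^{-r}$, so they lock when $r<\ell=2\ln S/\ln h$. Equation (2) solves $\rho\ell^d=\lambda_d$.

We first need a criterion for the loss of order. Throughout, $C$ and $c$ denote positive constants independent of $S$, $h$ and $R$. For a domain $D$, let $H_D$ contain the terms of (1) inside $D$, and let $E_D$ be its ground energy. Let $\gamma_D$ be the gap to the other sectors of total $S^z$. Define
$$\chi_D(x,y)=\langle S_x^+(H_D-E_D)^{-1}S_y^-\rangle_D+\langle S_y^-(H_D-E_D)^{-1}S_x^+\rangle_D,$$
$$\kappa(x,D)=\frac1{2S}\sum_{u\in D,\ v\notin D,\ u\sim v}\chi_D(x,u).$$
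The kernel $\chi_D$ is symmetric, and
$$0\le\chi_D\le 8S^2/\gamma_D,\qquad {\rm Prob}(\gamma_D<\gamma)\le CS|D|^2\gamma/h. \tag{3}$$

To see the second bound, add $t$ to every $\xi_x$ in $D$. The sector energies are linear in $t$, with slopes differing by at least $h$, and their minimum has at most $2S|D|$ corners. Hence $\gamma_D<\gamma$ only on a set of $t$ of length at most $4S|D|\gamma/h$. On each such line the joint density is bounded by its total variation, whose integral over all the lines is at most $C|D|$. This proves (3). With the Perron–Frobenius theorem in each connected component, it also gives uniqueness of the ground state.

For $x\in D\subset D'$ and $y\in D'\setminus D$ we have
$$\chi_{D'}(x,y)\le\frac1{2S}\sum_{u\in D,\ v\in D'\setminus D,\ u\sim v}\chi_D(x,u)\chi_{D'}(v,y),\qquad \langle S_x^+S_y^-\rangle_{D'}\le4S^2\kappa(x,D). \tag{4}$$
This is a Simon–Lieb inequality, established for the spin-1/2 XY model by Heeney, Lis, Ryan and Ueltschi [9]. We repeat the switching argument because we need the best constant allowed by number conservation.

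Write each spin as a sum of $2S$ spins 1/2, which we call qubits. By Perron–Frobenius the ground state is symmetric among the qubits of each site, so it is unchanged. Expand in world lines at inverse temperature $\beta$. Take one configuration in $D'$, with $S_x^+$ inserted at time $t$ and $S_y^-$ at time $0$, and another in $D$, with no insertions. Mark the time intervals during which a qubit of $D$ differs between the two. Each jump of a qubit of $D$ bounds exactly one marked interval.

Starting from the insertion at $x$, follow the marked intervals through the hops that bound them. Since $y\notin D$, this trail stops at a hop between some $u\in D$ and $v\notin D$. Exchange the two configurations along the trail. Each jump on it passes to the other configuration with its direction unchanged, and the sum of the occupations is preserved. The product of the weights is therefore preserved, except for the amplitude $1/2S$ of the last hop, which is broken into two insertions. Number conservation in $D$ makes these $S_u^-$ and $S_v^+$. Repeating the exchange undoes it, so the map is injective. The time-ordered correlations $G$ of $S^+$ and $S^-$ thus satisfy
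$$G_{D'}(x,t;y,0)\le\frac1{2S}\sum_{u,v}\int_0^\beta ds\,G_D(x,t;u,s)\,G_{D'}(v,s;y,0).$$
Either integrate over $t$, or bound the last factor by $4S^2$. Letting $\beta\to\infty$ gives (4).

For a single site $\chi_{\{x\}}(x,x)=2S/|h_x|$, so (4) includes
$$\chi_D(x,y)\le|h_x|^{-1}\sum_{v\in D,\ v\sim x}\chi_D(v,y)\qquad(x\ne y). \tag{5}$$
Let $B_L(x)$ be the cube of radius $L$ about $x$, and $B_L=B_L(0)$. By (4), statements 1) and 2) follow if, for all $L$ above an $S$-dependent threshold,
$${\rm Prob}\big[\kappa(0,B_L)>e^{-\sqrt L}\big]\le L^{-7d}. \tag{6}$$

We begin with 1D. Let $L\ge S$ exceed a large constant, and put $r=\lceil64\ln L/\ln h\rceil$. A *barrier* is a run of $r$ sites with $|h_x|\ge\sqrt h$. For $h\ge h_0$, a given run is a barrier with probability at least $(1-Ch^{-1/2})^r\ge\frac12L^{-1/10}$. By this and (3), the following hold except with probability $L^{-7}$: every subinterval of $B_L$ of length $L^{1/4}$ contains a barrier, and every subinterval has gap at least $L^{-13}$.

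For $x$ away from the ends, let $D$ be the interval extending through the nearest barrier on each side of $x$. Applying (5) $r$ times from each end of $D$ gives
$$\kappa(x,D)\le8SL^{13}(2/\sqrt h)^r\le 8L^{-2}\le\tfrac12 .$$
Starting from the origin, we can iterate (4) with such intervals at least $L^{3/4}/3$ times before reaching the boundary. Hence $\kappa(0,B_L)\le8L^{14}2^{-L^{3/4}/3}$. This proves (6) and statement 1).

For $d\ge2$ we need the geometry of the lakes. Let $h_1$ be a fixed multiple of $h_*$, and call a bond *$a$-strong* if $h_1^2|\xi_x\xi_y|\le a$. As $t\to0$,
$${\rm Prob}(|\xi_x\xi_y|\le t)\simeq4P(0)^2\,t\ln(1/t).$$
For two bonds with a common site the joint probability is at most $\int P(u)\min(1,Ct^2/u^2)\,du=O(t)$, which is smaller by a logarithm. Suppose $\ell\simeq b\ln S/\ln h_1$. By the Chen–Stein method [10], the $a$-strong bonds, rescaled by $1/\ell$, converge in distribution to a Poisson process of intensity
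$$\lambda=a\,(b/2)^d\,(h_*/h_1)^2\,\lambda_d. \tag{7}$$
Moreover, in a cube of side $C\ell$, with probability tending to one, no site lies on two such bonds.

We use two standard facts about the Poisson graph [11]. If $\lambda<\lambda_d$, the probability that a component meeting a given unit cube has diameter above $m$ decays exponentially in $m$. If $\lambda>\lambda_d$, then with probability tending to one as $m\to\infty$, the graph restricted to a cube of side $2m$ has a *crossing* component, coming within distance 1 of every face, and no other component has diameter above $m/2$.

Consider now the insulating side, $h\ge h_1=(1+\delta)h_*$. Set
$$b_x=h_1|\xi_x|\le|h_x|,\qquad \ell=\lceil(2+30\epsilon)\ln S/\ln h_1\rceil .$$
Choose $\epsilon\le1/20$ so small that (7), with $a=1+\epsilon$, is below $\lambda_d$. Let $X$ consist of the sites that lie on a $(1+\epsilon)$-strong bond or on two $(16d/\epsilon)^2$-strong bonds.

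Given a site $x$, let $\mathcal C$ be its cluster in $X\cup\{x\}$, with sites joined at $\ell^1$ distance at most $\ell$. From a fixed grid of cubes of side $\lfloor\epsilon\ell/d\rfloor$, take those that come within $\ell^1$ distance $(1-2\epsilon)\ell$ of $\mathcal C$, and call their union $D$. Then $D\setminus\mathcal C$ contains no site of $X$. We claim that the following hold except with probability $S^{-c}$:

(a) ${\rm diam}\,D\le(\ln S)^3$ and $\gamma_D\ge S^{-1-\epsilon}$;

(b) all sites within distance $(\ln S)^3$ of $x$ have $b_y\ge S^{-\epsilon}$, and every self-avoiding walk of $n\ge\ell/2$ steps starting at one of them visits at most $\epsilon n$ sites with $b_y<h_1^{1-\epsilon}$.

For (a), tile space with blocks of side $m\ell$. Call a block open if it contains a site of $X$ whose cluster in $X$ reaches distance $m\ell$ from that site. These events have finite-range dependence, and arbitrarily small probability for large $m$ and $S$. The blocks met by $\mathcal C$ form a connected set, and all but a bounded number of them are open. Counting connected sets, $\mathcal C$ meets more than $k$ blocks with probability at most $Ce^{-k}$. Otherwise $D$ belongs to a deterministic list of $C^k$ domains. Take $k=\lceil c\ln S\rceil$ with $C^k\le S^{\epsilon/2}$, and apply (3) to the whole list.

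For (b), the failure probability per starting site is at most
$$CS^{-\epsilon}+\sum_{n\ge\ell/2}(2d)^n2^{n+1}(Ch_1^{-\epsilon})^{\epsilon n}\le S^{-\epsilon^2/2}.$$

On $D\setminus\mathcal C$ define $W_{uv}=(b_ub_v)^{-1/2}$ for neighbors, and zero otherwise. By the definition of $X$, the row sums of $W$ are at most $(1+\epsilon)^{-1/2}+\epsilon/8\le1-\epsilon/4$. Expand $(1-W)^{-1}$ in walks and erase their loops. The loops at each site contribute at most $4/\epsilon$. By (b), the product of $W$ along a self-avoiding walk of $n\ge\ell/2$ steps is at most $h_1^{-(1-3\epsilon)n}$.

A boundary site $u$ of $D$ is more than $(1-2\epsilon)\ell-2$ steps from every neighbor $y$ of $\mathcal C$. Hence $\sum_y(1-W)^{-1}_{uy}\le h_1^{-(1-7\epsilon)\ell}$ for large $S$. Solving (5) on $D\setminus\mathcal C$, and using (3) on $\mathcal C$, we get
$$\chi_D(u,x)\le16d\,\frac{S^2}{\gamma_D}\sum_y\frac{(1-W)^{-1}_{uy}}{\sqrt{b_ub_y}}\le16d\,S^{3+2\epsilon}h_1^{-(1-7\epsilon)\ell}.$$
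Since $(1-7\epsilon)(2+30\epsilon)\ge2+4\epsilon$, it follows that $\kappa(x,D)\le C|D|S^{-2\epsilon}\le\frac12$.

Let $L_1=S^{c'}$ with $c'$ small, and let $L_1\le L\le L_1^2$. Except with probability $L^{-7d}$, every $x\in B_L$ has such a domain, and $1/\gamma_{B_L}$ is bounded by a fixed power of $L$. Iterating (4) gives $\kappa(0,B_L)\le L^C2^{-L/(2\ln^3S)}$, which proves (6) in this range.

Larger scales follow by a multiscale induction of the usual kind [12]. Let $L'>L_1^2$ and $L=\lfloor L'^{2/3}\rfloor$. Call $x$ singular if $\kappa(x,B_L(x))>e^{-\sqrt L}$. The probability that $B_{L'}$ contains two singular sites more than $2L$ apart is at most $CL'^{2d}L^{-14d}\le\frac12L'^{-7d}$. By (3) and $S\le L'^{1/c'}$, except with probability $\frac12L'^{-7d}$ every cube in $B_{L'}$ has $\chi,\kappa\le L'^C$.

At a nonsingular site, apply (4) with $B_L(x)$. At a singular site, first apply it with $B_{2L}(x)$, whose outside neighbors are nonsingular. In either case we move at most $4L$ and gain a factor $L'^Ce^{-\sqrt L}\le e^{-\sqrt L/2}$. After $L'/5L$ such moves, $\kappa(0,B_{L'})\le L'^Ce^{-L'/(10\sqrt L)}\le e^{-\sqrt{L'}}$. This proves (6) and statement 2).

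We turn to the superfluid side. The plan is to carry one extra particle through space-time along a random route, and to bound the second moment of the resulting change of weight. Averaging over unpredictable routes [13] was applied to classical order in Refs. [14,15]. Ref. [16] applied it to the dilute hard-sphere gas, with detours around bad regions and cancellation away from the encounters of two routes. We follow that strategy, in seven steps. The moves, and the estimates that make them work up to the threshold (2), are particular to the present model.

(i) Let $h\le h_1=(1-\delta)h_*$, and set
$$\ell=\lfloor(2-20\epsilon)\ln S/\ln h_1\rfloor,\qquad\bar h=h_1^{1+\epsilon},\qquad K=S^{1-\epsilon}.$$
Choose $\epsilon\le\min(\delta/3,1/20)$ so small that (7), with $a=1-\epsilon$, exceeds $\lambda_d$. A *lake* is the endpoint $x$ of a $(1-\epsilon)$-strong bond $(x,x+e_i)$. Join lakes at $\ell^1$ distance at most $\ell$.

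For $z\in\mathbb Z^d$, call the block $Q_z=m\ell(z+[-1,1]^d)$ *regular* if:

- it contains at most $M_0$ lakes, no two adjacent;
- they have a crossing component, and no other component has diameter above $m\ell/2$;
- $h_1|\xi_x|\le\bar h$ within distance 2 of $Q_z$.

The probability of regularity is arbitrarily close to one if $m$, $M_0$ and $S$ are taken large in that order. In each regular block fix a lake $x_z$ of the crossing component. The crossing components of neighboring regular blocks meet, because each contains a long path in their overlap.

A *link* is a shortest lattice path of 2 to $\ell$ steps between two lakes, with no lake in its interior. Suppose all blocks with index within sup-distance 3 of $z$ are regular, and $z'$ is one of these indices. Then we can fix a chain of at most $M=7^dM_0$ links from $x_z$ to $x_{z'}$, inside those blocks, which visits no lake twice.

From now on we keep the spin $S$ at each lake, with *level* $n_x=S+S_x^z$, and use $2S$ qubits at every other site.

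(ii) A lake cannot be nearly polarized at low energy. Let $\mathcal A$ be a set of lakes in regular blocks, at mutual distances at least 10. Let $\Pi$ project on the states with $\min(n_x,2S-n_x)\le30dK$ for all $x\in\mathcal A$. With $E$ the ground energy,
$$\Pi(H-E)\Pi\ge|\mathcal A|\,S\bar h^{-6}\,\Pi. \tag{8}$$

To prove this, take a minimizer $\phi$ of $\Pi H\Pi$. It can be chosen nonnegative and symmetric among the qubits of each site. We lower its energy by $S\bar h^{-6}$ near each $x\in\mathcal A$. The changes affect disjoint terms of $H$, so the gains add, and (8) follows from the variational principle. In $\phi$, the bonds at $x$ contribute $O(S^{1-\epsilon/2})$. Let $y$ be the partner of $x$ on its strong bond, and let $\mu^2=\langle(S_y^\perp)^2\rangle/S^2$, where $\perp$ denotes the components transverse to the field.

Suppose first that $\mu\ge\bar h^{-2}$. Measure each neighbor $v$ of $x$ in the coherent states [17], and prepare it again in the state found, $\Omega_v$. This multiplies each term involving one such neighbor by $S/(S+1)$, at a total cost $O(\bar h)$. Then put $x$ in the best coherent state. The terms involving $x$ now have energy $-S(h_x^2+|\Phi|^2)^{1/2}$, where $\Phi=\sum_v\Omega_v^\perp$.

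Because $\phi\ge0$, the cross terms in the mean of $|\Phi|^2$ are nonnegative. The mean of $|\Omega_y^\perp|^2$ is at least $\langle(S_y^\perp)^2\rangle/(S+1)^2\ge\mu^2/4$. Also $(h_x^2+|\Phi|^2)^{1/2}\ge|h_x|+|\Phi|^2/3\bar h$. We therefore gain at least $S\bar h^{-5}/12-O(S^{1-\epsilon/2})$.

Suppose next that $\mu<\bar h^{-2}$. The terms involving $x$ or $y$ then have energy at least $-S(|h_x|+|h_y|)-O(S\bar h^{-2})$. Put $\alpha_u=\max(|h_u|,1/2\bar h)$ for $u=x,y$, so that $\alpha_x\alpha_y\le1-\epsilon$. Replace the two spins by coherent states tilted from their fields by $\sin^2\theta_u=t/\alpha_u$, where $t=\epsilon/8\bar h$. Give them a common, uniformly random azimuth, so that their outside bonds average to zero. Since $1-\cos\theta\le\frac12(\sin^2\theta+\sin^4\theta)$, their energy relative to $-S(|h_x|+|h_y|)$ is at most
$$S\big[-t(1+\epsilon/2)+t+2\bar ht^2\big]=-S\epsilon^2/32\bar h .$$
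This proves (8).

(iii) Expand $\langle\psi|e^{-2t_0(H-E)}|\psi\rangle=1$ in world lines on a long interval $[-t_0,t_0]$, where $\psi$ is the ground state. The weight $w(\omega)$ of a configuration is the product of:

- the values of $\psi$ at the two ends;
- the factor $\exp\int(E+\sum_xh_xS^z_x)\,dt$;
- $1/2S$ for each hop;
- $J(n)=\sqrt{(n+1)(2S-n)}$ for each jump of a lake between $n$ and $n+1$.

Insertions of $S^\pm$ at lakes appear as additional jumps, and are not counted as hops.

Divide time in three ways: into *ticks* of length $K/S$, *windows* of length $1/100d$, and *slots* of length $T\simeq S^{1-8\epsilon}$. Each slot consists of $10M$ equal parts, each a union of windows, labeled by $(i,j)$ with $0\le i\le9$ and $1\le j\le M$.

The *cell* $(z,k)$ consists of the blocks with index within sup-distance 3 of $z$, during the ticks that meet $[(k-3)T,(k+3)T]$. It is *good* if these blocks are regular, each site has at most $40dK$ hops per tick, and each lake level stays at least $K$ away from $0$ and $2S$. It is *very good* if the same holds with $20dK$ and $2K$.

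Let $\mathcal Z$ be a set of cells with distinct $z$. Prescribe $r$ insertions, at most $K$ per lake. Then
$$\text{weight}\{\text{no cell of }\mathcal Z\text{ is very good}\}\le(2S)^r\,U(\mathcal Z),\qquad\mathbb E\,U(\mathcal Z)\le q^{|\mathcal Z|}. \tag{9}$$
Here $U$ depends on the disorder but not on the insertions, and $q$ can be made as small as we please.

To see this, keep at least $|\mathcal Z|/20^d$ cells whose indices $z$ are 10 or more apart. For each one with regular blocks, specify a site and a tick at which it fails, in one of at most $S^2$ ways. Either that site has more than $20dK$ hops, or it is a lake whose level stays within $30dK$ of $0$ or $2S$ throughout the tick.

In the first case, multiply the weight by $e^{\#\text{hops}-20dK}$. This multiplies the hopping terms at that site, of norm at most $8dS$, by $e$. In the second case, the evolution during the tick is compressed by $\Pi$. Now bound the time-ordered product by the product of the operator norms, using $H\ge E$ and (8). Each insertion gives $2S$, and each failure gives at most $e^{-6dK}$ or $e^{-K\bar h^{-6}}$. So we may take
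$$U=\prod_{\text{kept cells}}\big(1_{\text{some block is irregular}}+e^{-\sqrt S}\big),$$
whose factors are independent. This proves (9).

(iv) In a good cell we can carry a particle across a link $y_0,\dots,y_r$ during a given part of a slot. Choose a window of that part uniformly. At each interior site $y_i$, choose uniformly a qubit that does not hop in this window. There are at least $S$ such qubits. Choose $t_1$ uniformly in the middle third of the window. Choose $t_{i+1}-t_i$ uniformly in $(0,1/\bar h)$ if the qubit at $y_i$ is down, and in $(-1/\bar h,0)$ if it is up. Since $\ell\le Ch_1\ll\bar h$, all these times lie in the window.

Insert a hop from $y_{i-1}$ to $y_i$ at each time $t_i$, and flip the qubit at $y_i$ between $t_i$ and $t_{i+1}$. We call this an *event* $e$. Its probability density is $\pi(e)\le(30M/T)(\bar h/S)^{r-1}$. Apart from factors at lakes, it multiplies the weight by $A(e)\ge(2S)^{-r}\exp(-r)$. Hence
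$$\pi(e)/A(e)\le C\,S\,(6\bar h)^\ell/T. \tag{10}$$

A *route* is a sequence of cells $(z_s,k_s)$, $0\le s\le N$, such that the first coordinate of $z_s$ is $s$, $|z_{s+1}-z_s|_\infty\le3$, $|k_{s+1}-k_s|\le1$, and $k_0=k_N=0$. On a route of good cells we build a space-time curve $\Gamma$. Its step $s$ goes from $(x_{z_s},k_sT)$ to $(x_{z_{s+1}},k_{s+1}T)$. It crosses the $j$th link of the chain by an event in part $(s\bmod10,\,j)$ of slot $k_s$, and otherwise moves in time along lakes.

Raise the level by one wherever $\Gamma$ moves forward in time, and lower it wherever $\Gamma$ moves backward. Steps ten or more apart use disjoint sites. So the net level shift $\sigma(x,t)$ is at most 10 in size, and no two events of $\Gamma$ share both a site and a window. The result is an allowed configuration with $S^+$ inserted at $(x_{z_0},0)$ and $S^-$ at $(x_{z_N},0)$.

(v) We next choose the route. Fix $z$ with $10\le N=|z|_\infty\le R/10m\ell$. By symmetry, let its first coordinate be $N$. Benjamini, Pemantle and Peres [13] constructed a nearest-neighbor walk $Y_s$ on $\mathbb Z$, with $Y_0=0$, such that ${\rm Prob}(Y_{s+j}=y\mid Y_0,\dots,Y_s)\le Cj^{-3/4}$ for all $s$, $y$ and $j\ge1$.

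Take two independent copies $Y,Y'$, and put $\bar s=\min(s,N-s)$. The *base route* has $z_s=\lfloor sz/N\rfloor+Y_{\bar s}e_2$ and $k_s=Y'_{\bar s}$. For two independent base routes, let $\Delta_s$ be the sup-distance between the indices of their $s$th cells. For $s+j\le N/2$, the mean of $e^{-\Delta_{s+j}}$ given the first $s$ steps is at most $Cj^{-3/2}$, which is summable. Expanding the exponential and using $\Delta_s=\Delta_{N-s}$ gives an $\eta_0>0$, independent of $N$, such that
$$\Big\langle\exp\Big(\eta_0\sum_se^{-\Delta_s}\Big)\Big\rangle_{\rm routes}\le2. \tag{11}$$

We avoid bad cells by a construction from Lipschitz percolation [18]. Let $(s,u)$ denote the $s$th base cell shifted by $ue_2$, where $u\ge0$ is the *height*. A *climb* is a self-avoiding path that starts at height 0 and has two kinds of moves:

- $(s,u)\to(s,u+1)$, if $u<N$ and the cell $(s,u)$ is not good;
- $(s,u)\to(s\pm1,u-1)$, if $u\ge1$.

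Let $F(s)$ be the greatest height reached at $s$ by a climb. Then $|F(s+1)-F(s)|\le1$, and the cell $(s,F(s))$ is good unless $F(s)=N$. A climb with $j$ upward moves uses $j$ cells that are not good, all with distinct $z$. It stays within distance $j$ of its start, and there are at most $3^{2j+1}$ such climbs from a given start.

Sample a configuration with weight $w$, and a base route. If $F(0)=F(N)=0$ and $\max F<N$, apply (iv) to the route $(s,F(s))$. Otherwise discard the sample. Let $\nu(\omega)$ be the density of the output. For small $q$, (9) and the count of climbs give $\mathbb E\int\nu\ge\frac12$.

The total weight of configurations with the two insertions is $Z=\langle S^+_{x_0}S^-_{x_z}\rangle$, which we set to zero if either end block is irregular. By the Cauchy–Schwarz inequality,
$$\tfrac14\le\mathbb EZ\cdot\mathbb E\mathcal M,\qquad\mathcal M=\int\nu^2/w. \tag{12}$$

(vi) To estimate $\mathcal M$, write $\omega-\Gamma$ for the configuration from which $\Gamma$ produces $\omega$. Then $\mathcal M$ is the average over two base routes of
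$$\int d\omega\sum_{\Gamma,\Gamma'}\frac{w(\omega-\Gamma)\,w(\omega-\Gamma')}{w(\omega)}\;\pi(\Gamma\,|\,\omega-\Gamma)\,\pi(\Gamma'\,|\,\omega-\Gamma').$$
The sum is over curves that can have produced $\omega$, and $\pi(\Gamma|\cdot)$ is the product of the densities of the events of $\Gamma$.

Each qubit used by an event has exactly two hops in its window. So if an event of $\Gamma$ and one of $\Gamma'$ have a hop in common, or use the same qubit in the same window, they coincide. We then call the event *shared*. It has the same $s$ and $j$ on both curves.

Remove all events of both curves from $\omega$, and subtract $\sigma+\sigma'$ from the levels. This gives an allowed configuration $\omega_0$, with an insertion at each end of the curves and at each end of each shared event. We change variables to $\omega_0$, the heights $F,F'$, and the events. This only relabels jump times, so the Jacobian is one.

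Consider the ratio $w(\omega-\Gamma)w(\omega-\Gamma')/w(\omega)w(\omega_0)$. The field factors at lakes cancel, as do the factors $A(e)$ of unshared events. The remaining factors are as follows.

- A lake jump present in all four configurations gives $J(n-\sigma)J(n-\sigma')/J(n)J(n-\sigma-\sigma')$. This is 1 unless $\sigma\sigma'\ne0$, and then at most $e^{C/K^2}$. A step meets at most $CST$ such jumps, and $ST/K^2=O(S^{-6\epsilon})$.
- A jump at the end of an unshared event of $\Gamma$ gives $J(n-\sigma')/J(n)$. This is 1 unless $\sigma'\neq0$, and then at most $e^{C/K}$. The same holds with the curves exchanged.
- Each insertion of $\omega_0$ gives the inverse of two factors $J$, which is at most $2/KS$.
- Each shared event gives $1/A(e)$.

For an unshared event of $\Gamma$, the available qubits in $\omega-\Gamma$ and in $\omega_0$ differ by at most one per site. We may therefore replace its density by $\pi(e|\omega_0)$, which integrates to one. The cost is at most $(1+1/S)^\ell$, and there is no cost if $\Gamma'$ is far away.

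A shared event carries two factors of $\pi(e)$. Bound one of them, divided by $A(e)$, using (10). Sum the other over the qubits. The resulting density of the times is at most a sum of $2^\ell$ probability densities, one for each choice of signs, none of which depends on $\omega_0$. When we integrate over $\omega_0$ using (9), the two insertions of the event give $(2S)^2$. Its total cost is thus at most
$$\frac{CS(6\bar h)^\ell}{T}\;2^\ell\,\Big(\frac2{KS}\Big)^2(2S)^2\le CS^{-6\epsilon}, \tag{13}$$
because $(12\bar h)^\ell\le S^{2-16\epsilon}$. This is where the range $\ell\simeq2\ln S/\ln h$ enters. Similarly, the two ends of the curves give $16/K^2$.

Call step $s$ *close* if its cell on either route is within index distance 10 of some cell of the other route. We have shown that, after summing over which events are shared, a close step costs at most $1+\eta$, with $\eta=O(S^{-6\epsilon})$. Every other step costs exactly 1.

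(vii) It remains to sum over the heights, which depend on $\omega-\Gamma$ and $\omega-\Gamma'$ rather than on $\omega_0$. Define *large climbs* on the two base routes by allowing upward moves from every cell that is not very good in $\omega_0$. Let $F^+$ and $F'^+$ be the corresponding heights. The configurations $\omega-\Gamma$ and $\omega-\Gamma'$ differ from $\omega_0$ by at most 10 in each level and $20M$ hops per site. Hence $F\le F^+$ and $F'\le F'^+$.

For each large climb that starts at $s$ and has $j\ge1$ upward moves, mark the interval $[s-j-20,\,s+j+20]$. Let $I$ run over the components of the marked set. Heights are at most $|I|/2$ on $I$. They vanish near the ends of $I$ and outside the marked set. Call $I$ *active* if $\Delta_s\le4|I|$ for some $s\in I\cap[0,N]$.

In an inactive component, all cells at or below $F^+$ are more than distance 10 from the other route. They are therefore good in $\omega-\Gamma$ exactly when they are good in $\omega_0$. After its last visit to height 0, a climb stays at or below $F^+$ in a single component. So outside the active components, $F$ is determined by $\omega_0$, and likewise $F'$. Moreover, a close step either lies in an active component, or has zero heights and $\Delta_s\le30$.

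An active component $I$ contains disjoint marked intervals of total length at least $|I|/3$. Their climbs use at least $|I|/129$ cells that are not very good, all with distinct $z$. There are at most $C_0^{|I|}$ choices for these climbs together with the values of $F$ and $F'$ on $I$, where $C_0$ is an absolute constant.

Fix the active components, these choices, and the shared events. For each $\omega_0$, at most one choice of the remaining heights contributes. Integrate over the unshared events, then over $\omega_0$ using (9), then over the shared events, and finally average over the disorder. We obtain
$$\mathbb E\mathcal M\le\frac{16}{K^2}\Big\langle(1+\eta)^{\#\{s:\,\Delta_s\le30\}}\prod_s\Big[1+\sum_{i\ge\max(1,\Delta_s/4)}i\,\big(2C_0q^{1/129}\big)^i\Big]\Big\rangle_{\rm routes}.$$
For small $q$ and large $S$, the quantity being averaged is at most $\exp(\eta_0\sum_se^{-\Delta_s})$. Thus (11) gives $\mathbb E\mathcal M\le32/K^2$, and (12) gives $\mathbb EZ\ge K^2/128$.

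All correlations are nonnegative, so
$$\sum_{x\in Q_0,\ y\in Q_z}g(y-x)\ge S^{-2\epsilon}/128\qquad\text{for }10\le|z|_\infty\le R/10m\ell .$$
Summing over $z$ counts each displacement at most $C\ell^d$ times. For large $R$ we find $R^{-d}\sum_xg(x)\ge cS^{-2\epsilon}\ell^{-2d}\ge S^{-\delta}$. This proves statement 3).

The difference between one and higher dimensions is geometric. A chain cannot avoid its rare long barriers, and these destroy order at finite disorder for every $S$. In $d\ge2$ the barriers can be bypassed, and only the percolation distance between lakes matters. At any fixed disorder the ground state is then ordered for all large $S$, so the discontinuity at $S=\infty$ proposed in Ref. [3] does not occur in 2D. The boundary depends on the disorder distribution only through $P(0)$. The 2D transition reported in Ref. [3] lies near $h\approx11$, where the leading-order density $\rho$ gives only about six lakes in the largest sample. This suggests, though it does not prove, that the reported transition is a finite-size effect.

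Our results fix the phase boundary to relative accuracy $o(1)$, and the approach to (2) may be very slow. They do not show that there is a single transition inside the remaining window, and they do not cover $S=1/2$ in $d\ge2$. We have characterized the phases only by their off-diagonal correlations. The stiffness, the excitations and the critical exponents are not addressed here.

**References**

[1] M. Ma, B. I. Halperin and P. A. Lee, Phys. Rev. B **34**, 3136 (1986).

[2] M. P. A. Fisher, P. B. Weichman, G. Grinstein and D. S. Fisher, Phys. Rev. B **40**, 546 (1989).

[3] P. Nisamaneephong, L. Zhang and M. Ma, Phys. Rev. Lett. **71**, 3830 (1993).

[4] S. Mertens and C. Moore, Phys. Rev. E **86**, 061109 (2012). $\lambda_2$ is twice their critical filling factor for aligned squares.

[5] T. Kennedy, E. H. Lieb and B. S. Shastry, Phys. Rev. Lett. **61**, 2582 (1988).

[6] A. Klein and J. F. Perez, Commun. Math. Phys. **128**, 99 (1990).

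[7] J. P. Álvarez Zúñiga and N. Laflorencie, Phys. Rev. Lett. **111**, 160403 (2013).

[8] G. M. Falco, T. Nattermann and V. L. Pokrovsky, Phys. Rev. B **80**, 104515 (2009).

[9] L. Heeney, M. Lis, K. Ryan and D. Ueltschi, arXiv:2612.37706, Theorem 2.4. The classical inequality is due to B. Simon, Commun. Math. Phys. **77**, 111 (1980), and E. H. Lieb, *ibid.* **77**, 127 (1980).

[10] R. Arratia, L. Goldstein and L. Gordon, Ann. Probab. **17**, 9 (1989).

[11] M. D. Penrose, *Random Geometric Graphs* (Oxford, 2003), Chap. 10; M. D. Penrose and A. Pisztora, Adv. Appl. Probab. **28**, 29 (1996).

[12] H. von Dreifus and A. Klein, Commun. Math. Phys. **124**, 285 (1989).

[13] I. Benjamini, R. Pemantle and Y. Peres, Ann. Probab. **26**, 1198 (1998).

[14] E. Abbe, L. Massoulié, A. Montanari, A. Sly and N. Srivastava, Math. Stat. Learn. **1**, 227 (2018).

[15] C. Garban and T. Spencer, J. Math. Phys. **63**, 093302 (2022).

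[16] OpenAI, *Ground-state condensation in the dilute hard-sphere gas*, preprint (2026), github.com/openai/math.

[17] E. H. Lieb, Commun. Math. Phys. **31**, 327 (1973).

[18] N. Dirr, P. W. Dondl, G. R. Grimmett, A. E. Holroyd and M. Scheutzow, Electron. Commun. Probab. **15**, 14 (2010).
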